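\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CN}{\mathcal{CN}}
\newcommand{\UH}{\mathrm{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\bA}{\bm{A}}
\newcommand{\ba}{\bm{a}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bc}{\bm{c}}
\newcommand{\be}{\bm{e}}
\newcommand{\bff}{\bm{f}}
\newcommand{\bh}{\bm{h}}
\newcommand{\bp}{\bm{p}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
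\newcommand{\bPi}{\bm{\Pi}}

\begin{document}
\title{The Sharp Threshold of AMP for Phase Retrieval:\\
Exact Recovery and a Converse for Polynomials of Linear Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ma, Xu and Maleki showed that an approximate message passing (AMP) algorithm with an informative start recovers a signal in $\CC^n$ from $m\approx\delta n$ phaseless Gaussian measurements, with vanishing error, once $\delta>64/\pi^2-4\approx2.485$. Bayesian AMP was later found to have a threshold $\delta_\star\approx2.027$. It is conjectured that no efficient method does better, although $2n$ measurements determine the signal. We prove this conjecture for polynomial estimators. If $\delta<\delta_\star$, every estimator of degree at most $cn$ in the sensing matrix has error bounded away from zero, however it depends on the observations. If $\delta>\delta_\star$, we obtain exact recovery at a linear rate with no initial estimate. For $2<\delta<\delta_\star$ we find the quality of the initial estimate at which the first behavior gives way to the second. The lower bound holds for every real or complex generalized linear model with Gaussian design and a signal uniform on the sphere. It is proved by an induction on the degree, each step of which reproduces one step of state evolution.
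\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Notations}
Vectors and matrices are set in bold, $\bA^\UH$ is the conjugate transpose, and $\CN$ is the circular complex Gaussian law. We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_F$ for the Frobenius norm. For a random scalar, vector or tensor $X$, $\nn{X}^2$ is the expected sum of the squared moduli of its entries, and $\langle\cdot,\cdot\rangle$ is the corresponding inner product. The signal is a unit vector $\bx$. We put $\bPi=\bm I-\bx\bx^\UH$ and $\dist(\bv,\bx)=\min_\theta\|\bv-e^{\mathrm i\theta}\bx\|$. A polynomial in complex variables may also involve their conjugates. The symbols $\partial,\bar\partial,\nabla,\bar\nabla$ denote Wirtinger derivatives. Applied to vectors, $O_P$ and $o_P$ refer to the Euclidean norm. ``With high probability'' means with probability tending to one.

\subsection{Informal statement of our results}
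In Gaussian phase retrieval one knows a matrix $\bA\in\CC^{m\times n}$ with i.i.d.\ $\CN(0,1)$ entries, observes
\begin{equation}\label{eq:model}
y_j=|(\bA\bx)_j|,\qquad j=1,\dots,m,
\end{equation}
and seeks $\bx$ up to a phase. Let $m/n\to\delta$. The main theorem of Ma, Xu and Maleki \cite[Theorem 2]{MXM} concerns their algorithm AMP.A. It says that the state evolution converges to the signal if $\delta>64/\pi^2-4$ and the initial estimate is correlated with $\bx$. For $\delta>2$ they prove local convergence, and they leave open how to reach the basin of attraction. Maillard et al.\ \cite{MLKZ} then computed the threshold of Bayesian AMP to be $\delta_\star\approx2.027$. Three questions remain.
\begin{enumerate}
\item[Q.1] Can $\delta_\star$ be lowered in turn, perhaps by a method unrelated to message passing?
\item[Q.2] State evolution gives any fixed accuracy as $n\to\infty$. Can one converge to the signal itself, on a single instance, for every $\delta>\delta_\star$?
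\item[Q.3] How good must an initial estimate be when $2<\delta<\delta_\star$?
\end{enumerate}

\noindent\textbf{Informal result 1.} If $\delta<\delta_\star$, there is $c>0$ such that no estimator of degree at most $cn$ in $\bA$ has vanishing error. The coefficients of the estimator may be arbitrary functions of $\by$.

\medskip
\noindent\textbf{Informal result 2.} If $\delta>\delta_\star$, then with high probability an algorithm that sees only $(\bA,\by)$ reaches every accuracy $\epsilon>0$, in $O(n^2\log(n/\epsilon))$ arithmetic operations.

\medskip
\noindent\textbf{Informal result 3.} For $2<\delta<\delta_\star$ there is an explicit number $\gamma_\star(\delta)\in(0,\infty)$ with the following property. An independent initial estimate whose signal-to-noise ratio exceeds $\gamma_\star(\delta)$ leads to exact recovery. If the ratio is below $\gamma_\star(\delta)$, polynomials of degree $cn$ still fail.

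\medskip
Some comments on the scope of these results are in order.
\begin{enumerate}
\item Result 2 strengthens the theorem of \cite{MXM} in its threshold, in its hypothesis on the start, and in its mode of convergence. The number $\delta_\star$ itself is not new. Our main addition to the literature is the converse, which together with Results 2 and 3 gives the whole phase boundary.
\item We prove $2<\delta_\star\le17/8$. The decimal value $2.027$ is the numerical evaluation of \cite{MLKZ}, and no proof uses it.
\item The converse is unconditional, but it is a statement about polynomials. It does not rule out all polynomial-time algorithms; see Section \ref{sec:limits}.
\end{enumerate}

\subsection{Related work}

\subsubsection{Existing theoretical work}
Wirtinger flow \cite{CLS} and nonsmooth methods \cite{DR,DDP} converge to the signal when $m/n$ exceeds a large constant or a logarithm. The last stage of our algorithm is the Polyak method of Davis, Drusvyatskiy and Paquette \cite{DDP}. We use their mechanism of convergence, and verify the sharpness it requires for every $\delta>2$. Spectral estimators, including the one used here, were analyzed in \cite{LL,MM}.

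Low-degree lower bounds for estimation were developed by Schramm and Wein \cite{ScW} and Sohn and Wein \cite{SoW}. In the spiked Wigner model, AMP is known to be optimal among polynomials of constant degree \cite{MW} and of degree $o(n^{1/60})$ \cite{Li}. Fu, Jones, Sohn and Wein \cite{FJSW} recently reached degree $o(n)$. Their theorem is the closest analogue of our converse. It rests on a dual certificate built from a graph expansion, and it concerns additive Gaussian noise. In \eqref{eq:model} there is no noise, and given $\bx$ and $y_j$ the law of a row of $\bA$ is singular. Our proof uses neither certificates nor graph expansions. For single-index models, the low-degree bounds we know of, such as \cite{DPLB}, concern the onset of weak recovery. That happens at $\delta=1$ here \cite{MM}.

\subsubsection{Existing work based on AMP}
Generalized AMP is due to Rangan \cite{Rangan}, and rigorous state evolution goes back to \cite{BM}. The thresholds of Bayesian AMP were computed in \cite{BKMMZ} for real signals and in \cite{MLKZ} for complex ones. A corrected spectral start was proposed in \cite[Appendix F]{MXM}. Mondelli and Venkataramanan \cite{MV} justified such a start by comparison with an artificial AMP run, and we use their device. For real signals, Chen, Shen and Xu \cite{CSX} reach any fixed accuracy from a random start above the AMP threshold. Celentano, Montanari and Wu \cite{CMW} proved that Bayesian AMP is optimal among first-order methods with a bounded number of iterations. Our converse imposes no iterative structure and allows the degree to be proportional to $n$.

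\subsubsection{Fundamental limits}\label{sec:limits}
Exactly $2n$ measurements are needed to determine almost every complex signal \cite{Xu}. Since $\delta_\star>2$, our converse covers an interval of $\delta$ in which the data determine the signal. For real signals without noise, lattice reduction succeeds with $n+1$ measurements \cite{AHSS,SZB}. Such methods are a known exception to low-degree predictions. They exploit the discreteness of the missing signs, and we know of no analogue for complex phases.

\subsection{Organization of the paper}
Section \ref{sec:main} defines the algorithm and states the theorems for complex signals. Section \ref{sec:real} states their real counterparts. The proofs occupy Section \ref{sec:proofs}, except for the changes needed over the reals, which are in Appendix \ref{app:real}.

\section{Asymptotic analysis}\label{sec:main}

\subsection{Asymptotic framework and state evolution}
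Throughout, $m/n\to\delta\in(0,\infty)$, the unit vector $\bx$ is independent of $\bA$, and $\bz=\bA\bx$. This is the model of \cite{MXM} after rescaling, with the norm of the signal taken as known.

\begin{definition}
An initial estimate of quality $\gamma\ge0$ is a vector $\bx^0$ such that $(\bx,\bx^0)$ is independent of $\bA$, and $|\bx^\UH\bx^0|^2\to\gamma$ and $\|\bPi\bx^0\|\to1$ in probability.
\end{definition}
In the notation of \cite{MXM}, $\gamma=|\alpha_0|^2/\sigma_0^2$.

\begin{definition}\label{def:Lambda}
Let $Z,B$ be independent $\CN(0,1)$ variables and $Y=|Z|$. For $s\ge0$ and $R>0$ put $P=\sqrt sZ+B$, $\Xi=Z-\sqrt sB$ and $I=\one\{|Z|\le R\}$. Define
\[
\Lambda(s)=\E\big|\E[\Xi\mid P,Y]\big|^2,\qquad
\Lambda_R(s)=\E\Big[I\,\big|\E[\Xi\mid P,Y,I]\big|^2\Big].
\]
\end{definition}
The number $\Lambda_R(s)$ is the mean of $|\E[\Xi I\mid P,Y]|^2/\E[I\mid P,Y]$, which is at most $\E[|\Xi|^2\mid P,Y]$. Dominated convergence gives
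\begin{equation}\label{eq:trunc}
\lim_{R\to\infty}\Lambda_R(s)=\Lambda(s).
\end{equation}
Given $(P,Y)$, the phase of $Z$ has a von Mises law. In terms of the modified Bessel functions $\mathsf I_0,\mathsf I_1$,
\begin{equation}\label{eq:M}
M_s(p,y):=\E[\Xi\mid P=p,Y=y]=(1+s)\,y\,\frac{\mathsf I_1(2\sqrt s\,y|p|)}{\mathsf I_0(2\sqrt s\,y|p|)}\,\frac p{|p|}-\sqrt s\,p .
\end{equation}

Call a measurable function $g(p,y)$ \emph{admissible} if $g(0,\cdot)$ is bounded and $g(\cdot,y)$ is Lipschitz uniformly in $y$. Given admissible $g_t$ and numbers $\beta_t\in[0,1]$, consider the AMP recursion
\begin{equation}\label{eq:amp}
\begin{aligned}
\bu^t&=g_t(\bp^t,\by),\\
\bv^{t+1}&=\beta_t\Big(\frac{\bA^\UH\bu^t}{\sqrt{mn}}-\sqrt\delta\,b_t\bv^t\Big)+\sqrt{1-\beta_t^2}\;\bv^0,\\
\bp^{t+1}&=\bA\bv^{t+1}-\beta_t\bu^t/\sqrt\delta .
\end{aligned}
\end{equation}
Here $g_t$ acts entrywise. Starting from $\mu_0\ge0$, the constants are given by
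\begin{equation}\label{eq:se}
U_t=g_t(\mu_tZ+B,Y),\quad b_t=\E[\bar BU_t],\quad
\mu_{t+1}=\beta_t\sqrt\delta\,\E\big[(\bar Z-\mu_t\bar B)U_t\big]+\sqrt{1-\beta_t^2}\,\mu_0 .
\end{equation}
We only use choices for which $\E|U_t|^2=1$ and every $\mu_t$ is real and nonnegative. The next lemma is standard state evolution. Section \ref{sec:pfSE} proves it in the complex form that we need.

\begin{lemma}[state evolution]\label{lem:se}
Let $(\bx,\bv^0)$ be independent of $\bA$, with $\bx^\UH\bv^0\to\mu_0$ and $\|\bPi\bv^0\|\to1$ in probability, and let $\bp^0=\bA\bv^0$. Then for each $t$, $\bx^\UH\bv^t\to\mu_t$ and $\|\bPi\bv^t\|\to1$ in probability.
\end{lemma}

\subsection{Convergence for the noiseless model}
The best choice of $g_t$ and $\beta_t$ makes $s_t=\mu_t^2$ follow the map $s\mapsto\gamma+\delta\Lambda(s)$. This leads to two thresholds:
\[
\delta_\star=\sup_{s>0}\frac s{\Lambda(s)},\qquad \gamma_\star(\delta)=\sup_{s\ge0}\big(s-\delta\Lambda(s)\big).
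\]

\begin{lemma}[location of the thresholds]\label{lem:thr}
$\Lambda$ is continuous, and positive on $(0,\infty)$. We have $2<\delta_\star\le17/8$. The number $\gamma_\star(\delta)$ is infinite for $\delta\le2$, finite and positive for $2<\delta<\delta_\star$, and zero for $\delta\ge\delta_\star$.
\end{lemma}

The algorithm has three stages. Its parameters $T$ and $R_0,\dots,R_{T-1}$ depend only on $(\delta,\gamma)$.
\begin{enumerate}
\item \emph{Start.} If an initial estimate of quality $\gamma>0$ is used, set $\bv^0=\bx^0$, $\bp^0=\bA\bx^0$ and $s_0=\gamma$. Otherwise set $\gamma=0$ and
\[
\bm D=\mathrm{diag}(\one\{y_j^2>2\}),\quad \tau=\delta\,\PP(Y^2>2),\quad \ell=\E[Y^2-1\mid Y^2>2],\quad s_0=\frac{\tau\ell^2-1}{1+\ell}.
\]
Let $\bv^0$ be a top eigenvector of $\bA^\UH\bm D\bA$ of norm $\sqrt{1+s_0}$, and let $\bp^0=(\bm I+\bm D/(\tau\ell))^{-1}\bA\bv^0$.
\item \emph{Message passing.} Run $T$ steps of \eqref{eq:amp} with $\mu_t=\sqrt{s_t}$ and
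\[
g_t(p,y)=\frac{M_{s_t}(p,y)\one\{y\le R_t\}}{\sqrt{\Lambda_{R_t}(s_t)}},\qquad s_{t+1}=\gamma+\delta\Lambda_{R_t}(s_t),\qquad \beta_t^2=1-\frac\gamma{s_{t+1}} .
\]
\item \emph{Refinement.} Start from $\hat\bx_0=\bv^T/\|\bv^T\|$ and iterate
\begin{equation}\label{eq:polyak}
\hat\bx_{k+1}=\hat\bx_k-\frac{\|\bm r_k\|_1}{m}\,\frac{\bm d_k}{\|\bm d_k\|^2},\qquad
\bm r_k=|\bA\hat\bx_k|^2-\by^2,\qquad
\bm d_k=\frac2m\bA^\UH\mathrm{diag}(\mathrm{sign}\,\bm r_k)\bA\hat\bx_k .
\end{equation}
Squares are taken entrywise, and $\hat\bx_{k+1}=\hat\bx_k$ if $\bm d_k=\bm0$.
\end{enumerate}

\begin{theorem}[exact recovery]\label{thm:up}
Consider the model \eqref{eq:model} with any sequence of unit signals. Assume either that $\delta>\delta_\star$ and no initial estimate is used, or that an initial estimate of known quality $\gamma>\gamma_\star(\delta)$ is used. There are a choice of parameters and a constant $c>0$ such that, with high probability,
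\[
\dist(\hat\bx_k,\bx)\le(1-c)^k\qquad\text{for all }k\ge0 .
\]
This remains true if the eigenvector in Stage 1 is computed by $O(\log n)$ power iterations from a random vector.
\end{theorem}
Each iteration costs $O(mn)$ operations. The proof is in Section \ref{sec:pfup}.

\subsection{A matching lower bound, with or without noise}
For the converse we allow any observation channel. Fix a Markov kernel $Q$, and draw $y_j$ from $Q(\cdot\mid z_j)$ independently for each $j$. In Definition \ref{def:Lambda}, draw $Y$ from $Q(\cdot\mid Z)$; then \eqref{eq:trunc} still holds. This covers \eqref{eq:model} and the noisy model of \cite{MXM}.

Let $\bx$ be uniform on the unit sphere. The estimator also receives
\begin{equation}\label{eq:side}
\bx^0=\sqrt\gamma\,\bx+\bw_0/\sqrt n,\qquad \bw_0\sim\CN(\bm0,\bPi),
\end{equation}
where $\bw_0$ is independent of $(\bA,\by)$ given $\bx$. This is an initial estimate of quality $\gamma$.

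\begin{definition}
An estimator of degree $D$ is a vector or matrix whose entries are polynomials of degree at most $D$ in the entries of $(\bA,\bx^0)$, with coefficients that are arbitrary measurable functions of $\by$.
\end{definition}
Degree $cn$ accommodates a linear number of power iterations for any spectral method. It also accommodates order $\log n$ steps of AMP with polynomial nonlinearities of bounded degree.

\begin{theorem}[polynomials cannot pass a fixed point]\label{thm:low}
Let $\gamma\ge0$ and $\sigma>0$ satisfy
\[
\gamma+\delta\Lambda(\sigma)<\sigma,
\]
and put $q=\sigma/(1+\sigma)$. There are $c>0$ and events $\mathcal E_n$, with $\PP(\mathcal E_n)\to1$, such that the following holds for all large $n$. Every vector estimator $\bff$ and every matrix estimator $\bm F$ of degree $cn$ satisfy
\begin{gather}
\E\big[|\bx^\UH\bff|^2\one_{\mathcal E_n}\big]\le q\,\E\big[\|\bff\|^2\one_{\mathcal E_n}\big],\label{eq:ratio}\\
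\E\|\bff-\bx\|^2\ge(1-q)\PP(\mathcal E_n),\qquad
\E\|\bm F-\bx\bx^\UH\|_F^2\ge(1-q^2)\PP(\mathcal E_n).\label{eq:mse}
\end{gather}
The event $\mathcal E_n$ depends only on $(\bz,\by)$, and in the model \eqref{eq:model} only on $\by$.
\end{theorem}

The proof is in Section \ref{sec:pflow}. The bound \eqref{eq:ratio} is insensitive to the global phase and to the scale of $\bff$. If $\gamma<\gamma_\star(\delta)$, some $\sigma$ meets the hypothesis of the theorem. We therefore obtain the complement of Theorem \ref{thm:up}.

\begin{corollary}[sharpness]\label{cor}
In the model \eqref{eq:model}, let $\delta<\delta_\star$ and $0\le\gamma<\gamma_\star(\delta)$. Then \eqref{eq:ratio} and \eqref{eq:mse} hold for some $q<1$ and $c>0$.
\end{corollary}

The value of $q$ is also matched by AMP. Take $\gamma>0$ in the model \eqref{eq:model}, and suppose that $\gamma+\delta\Lambda(s)-s$ changes sign at its first zero $s_\infty$. By Lemma \ref{lem:se}, Stage 2 attains every squared correlation below $s_\infty/(1+s_\infty)$. Theorem \ref{thm:low} gives \eqref{eq:ratio} for every $q$ above this number.

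\section{Extension to real-valued signals}\label{sec:real}

\subsection{The algorithm}
Let $\bx\in\mathbb R^n$, replace $\CN$ by $\mathcal N$ everywhere, and let $\dist$ minimize over signs. Keep the definitions of $\Lambda$, $\delta_\star$, $\gamma_\star$ and of the three stages. Formula \eqref{eq:M} becomes
\[
M_s(p,y)=(1+s)\,y\tanh(\sqrt s\,yp)-\sqrt s\,p .
\]
Numerically, $\delta_\star\approx1.13$ in this case \cite{BKMMZ,CSX}.

\subsection{Asymptotic analysis}
\begin{theorem}[real signals]\label{thm:real}
In the real model $1<\delta_\star<\infty$, and $\gamma_\star(\delta)$ is finite exactly when $\delta>1$. Theorems \ref{thm:up} and \ref{thm:low} and Corollary \ref{cor} hold as stated.
\end{theorem}

\section{Proofs of our main results}\label{sec:proofs}

\subsection{Background on Gaussian and invariant polynomials}\label{sec:back}
The norm of an $N_1\times N_2$ standard Gaussian matrix with $N_1,N_2=O(n)$ is at most $\sqrt{N_1}+\sqrt{N_2}+o_P(\sqrt n)$.

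A polynomial $F$ of a standard complex Gaussian vector $\bw$ has an orthogonal decomposition $F=\sum_lF_{[l]}$ into Hermite components of total degree $l$. The number operator multiplies $F_{[l]}$ by $l$. We use three standard identities \cite{Janson}. First, if $\bw'=\rho\bw+\sqrt{1-\rho^2}\,\bw''$, with $\rho\in[-1,1]$ and $\bw''$ an independent copy of $\bw$, then
\begin{equation}\label{eq:mehler}
\E\big[F(\bw)\overline{F(\bw')}\big]=\sum_l\rho^l\nn{F_{[l]}}^2 .
\end{equation}
Second, derivatives of order $r$ send Hermite degree $l$ to Hermite degree $l-r$, and
\begin{equation}\label{eq:deriv}
\sum_{a+b=r}\frac{\nn{\nabla^a\bar\nabla^bF_{[l]}}^2}{a!\,b!}=\binom lr\nn{F_{[l]}}^2 .
\end{equation}
Third, for $B\sim\CN(0,1)$ and a polynomial $\psi$,
\begin{equation}\label{eq:scalar}
\E|\psi(B)|^2=\sum_{a,b\ge0}\frac{|\E\,\partial^a\bar\partial^b\psi(B)|^2}{a!\,b!},\qquad \E[B\psi(B)]=\E\,\bar\partial\psi(B).
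\end{equation}

\begin{lemma}\label{lem:fock}
Let $\bw_j$, $j\in J$, be independent standard complex Gaussian vectors of dimension $n-1$. Let $h_j$ be polynomials of degree at most $d$ in these vectors. Their coefficients may be square-integrable random variables independent of the $\bw_j$. Then
\[
\nn{\textstyle\sum_j(\bw_j-\bar\nabla_{\bw_j})h_j}^2\ge(n-1-d)\sum_j\nn{h_j}^2,\qquad
\nn{\textstyle\sum_j\bar\nabla_{\bw_j}h_j}^2\le(|J|+d)\sum_j\nn{h_j}^2 .
\]
\end{lemma}
\begin{proof}
Let $(c_{\alpha\beta})$ be an array of distinct Wirtinger derivatives in the Gaussian coordinates, where $\beta$ takes $N$ values. The commutator of $c_{\alpha\beta}$ with the adjoint $c^*_{\alpha'\beta}$ is $\one\{\alpha=\alpha'\}$. Hence, for polynomials $F_\alpha$ of degree at most $d$,
\[
\sum_\beta\nn{\textstyle\sum_\alpha c^*_{\alpha\beta}F_\alpha}^2
=N\sum_\alpha\nn{F_\alpha}^2+\sum_{\alpha,\alpha',\beta}\langle c_{\alpha'\beta}F_\alpha,c_{\alpha\beta}F_{\alpha'}\rangle .
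\]
By Cauchy--Schwarz and \eqref{eq:deriv} with $r=1$, the last sum has modulus at most $d\sum_\alpha\nn{F_\alpha}^2$.

The adjoint of $\partial/\partial w_{ji}$ is $w_{ji}-\partial/\partial\bar w_{ji}$. Taking $\alpha=j$ and $\beta=i$ gives the first bound. Now take $\alpha=i$, $\beta=j$ and $c_{ij}=\partial/\partial\bar w_{ji}$. This shows that the adjoint of the map $(h_j)\mapsto\sum_j\bar\nabla_{\bw_j}h_j$ has squared norm at most $|J|+d$ on polynomials of degree at most $d$. The second bound follows.
\end{proof}

Consider polynomials in several vectors $\ba_j\in\CC^n$, and let a unitary matrix $\bm U$ act on all of these vectors at once. A scalar polynomial $h$ is \emph{invariant} if $h(\bm U\ba)=h(\ba)$ for all $\bm U$. A $\CC^n$-valued polynomial $\bff$ is \emph{equivariant} if $\bff(\bm U\ba)=\bm U\bff(\ba)$. The first fundamental theorem of invariant theory \cite{Weyl} states that every invariant polynomial is a polynomial in the products $\ba_j^\UH\ba_k$.

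Give each vector a positive integer weight. The weight of a monomial is the sum of the weights of its factors. The weight of a polynomial is the largest weight of its monomials.

\begin{lemma}\label{lem:decomp}
An equivariant polynomial of weight at most $d$ can be written as $\bff=\sum_j(\ba_j-\bar\nabla_{\ba_j})h_j$, where the $h_j$ are invariant and have weight at most $d-1$. In particular $\bff=\bm0$ if $d=0$.
\end{lemma}
\begin{proof}
Apply the fundamental theorem to $\bb^\UH\bff(\ba)$, and keep the terms that are conjugate-linear in $\bb$ and of weight at most $d$ in $\ba$. This gives $\bff=\sum_j\ba_jp_j$ with $p_j$ invariant of weight at most $d-1$. The difference $\bff-\sum_j(\ba_j-\bar\nabla_{\ba_j})p_j=\sum_j\bar\nabla_{\ba_j}p_j$ is equivariant and has smaller weight. Induct on $d$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:se}}\label{sec:pfSE}
We use Gaussian conditioning \cite{BM}, in the sequential form of \cite{Lu,CSX}. Condition on $(\bx,\bv^0)$ and write $\bA=\bz\bx^\UH+\bm W$. The matrix $\bm W=\bA\bPi$ is independent of $\bz$. Fix a horizon $T$. Let $\be_0,\dots,\be_T\perp\bx$ and $\bff_0,\dots,\bff_T$ be the Gram--Schmidt orthonormalizations of $(\bPi\bv^t)$ and $(\bu^t)$. When a vector lies in the span of its predecessors, choose the next basis vector by any fixed rule.

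Reveal $\bm W\be_0,\bm W^\UH\bff_0,\bm W\be_1,\dots$ in this order. Each direction is determined by what was revealed earlier, so the unexplored block of $\bm W$ stays standard Gaussian. Pad each newly revealed part with fresh Gaussians in the finitely many explored directions. This produces vectors $\bm\xi_t\sim\CN(\bm0,\bm I_m)$ and $\bm\eta_t\sim\CN(\bm0,\bPi)$, each independent of $\bz$ and of its past, such that
\[
\bm W\be_t=\bm\xi_t+\sum_{r<t}\bff_r\bm\eta_r^\UH\be_t+O_P(1),\qquad
\bm W^\UH\bff_t=\bm\eta_t+\sum_{r\le t}\be_r\bm\xi_r^\UH\bff_t+O_P(1).
\]
By independence, $\bm\eta_r^\UH\be_t=O_P(1)$ for $r\ge t$, and $\bm\xi_r^\UH\bff_t=O_P(1)$ for $r>t$. Put $\bm G=\sum_r\bm\xi_r\be_r^\UH$ and $\bm H=\sum_r\bm\eta_r\bff_r^\UH$. Then
\begin{equation}\label{eq:rep}
\bm W\bv^t=(\bm G+\bm H^\UH)\bv^t+O_P(\|\bv^t\|),\qquad
\bm W^\UH\bu^t=(\bm H+\bm G^\UH)\bu^t+O_P(\|\bu^t\|).
\end{equation}

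We prove the lemma by induction on $t$, together with
\begin{equation}\label{eq:p}
\bp^t=\mu_t\bz+\bm G\bv^t+o_P(\sqrt n).
\end{equation}
The case $t=0$ holds because $\bm H^\UH\bv^0=O_P(1)$. Assume the claims at time $t$. Then $\bm G\bv^t=\sum_r\theta_r\bm\xi_r$, where $\theta_r=\be_r^\UH\bv^t$ and $\sum_r|\theta_r|^2\to1$. Since $g_t$ is admissible, the law of large numbers holds uniformly over bounded $\theta$. It gives
\[
\|\bu^t\|^2/m\to1,\qquad \bz^\UH\bu^t/m\to\E[\bar ZU_t],\qquad \bm\xi_r^\UH\bu^t/m=b_t\theta_r+o_P(1).
\]
Thus $\bm G^\UH\bu^t/m=b_t\bPi\bv^t+o_P(1)$. Substituting into \eqref{eq:amp} and \eqref{eq:rep}, we get
\begin{equation}\label{eq:v}
\bv^{t+1}=\mu_{t+1}\bx+\beta_t\frac{\bm H\bu^t}{\sqrt{mn}}+\sqrt{1-\beta_t^2}\;\bPi\bv^0+o_P(1).
\end{equation}
The vectors $\be_0,\bm\eta_0/\sqrt n,\dots,\bm\eta_T/\sqrt n$ are asymptotically orthonormal. Hence $\|\bPi\bv^{t+1}\|\to1$ and $\bm H^\UH\bv^{t+1}=\beta_t\bu^t/\sqrt\delta+o_P(\sqrt n)$. By \eqref{eq:rep}, this proves \eqref{eq:p} at time $t+1$. \qed

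\subsection{Proof of Lemma \ref{lem:thr}}\label{sec:pfthr}
Continuity follows from \eqref{eq:M} by dominated convergence, and $\Lambda(0)=0$. The variable $\xi=\Xi/\sqrt{1+s}$ is $\CN(0,1)$ and independent of $P$. Also $\sqrt{1+s}\,Z=\omega+\xi$, where $\omega=\sqrt{s/(1+s)}\,P\sim\CN(0,s)$. Therefore, with $X$ a standard exponential variable,
\begin{equation}\label{eq:J}
\Lambda(s)=(1+s)\,\E J(sX),\qquad J(\lambda)=\E\Big|\E\big[\xi\bigm||\sqrt\lambda+\xi|\big]\Big|^2 .
\end{equation}

\emph{Upper bound on $\delta_\star$.} Projecting $\xi$ onto $|\sqrt\lambda+\xi|^2-\lambda-1$ gives $J(\lambda)\ge\lambda/(1+2\lambda)$. With $a=1/(2s)$, it follows that
\[
2\Lambda(s)/s\ge\Phi(a):=(1+2a)u(a),\qquad u(a)=\E\frac X{X+a}=1-ae^a\int_a^\infty\frac{e^{-t}}t\,dt .
\]
We have $\Phi(0+)=1$, $\Phi(\infty)=2$ and $au'=(1+a)u-1$. At a critical point of $\Phi$, the last identity yields
\[
\Phi(a)=\frac{(1+2a)^2}{1+5a+2a^2}=\frac{16}{17}+\frac{(1-6a)^2}{17(1+5a+2a^2)} .
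\]
Hence $\Phi\ge16/17$ everywhere, and $\delta_\star\le17/8$. Since $\Phi(0+)=1$, we also have $\liminf_{s\to\infty}\Lambda(s)/s\ge1/2$. So $\gamma_\star(\delta)<\infty$ for $\delta>2$.

\emph{Lower bound on $\delta_\star$.} Write $\sqrt\lambda+\xi=\varrho e^{\mathrm i\theta}$. Given $\varrho$, the angle has density proportional to $e^{\kappa\cos\theta}$, where $\kappa=2\sqrt\lambda\varrho$. The conditional mean of $\xi$ is real, so
\[
\tfrac12-J(\lambda)=\E\,\mathrm{Var}(\mathrm{Re}\,\xi\mid\varrho)=\frac1{4\lambda}\,\E\,\mathrm{Var}(\kappa\cos\theta\mid\varrho)\ge0 .
\]
As $\kappa\to\infty$, Laplace's method shows that $\kappa(1-\cos\theta)$ converges, with all moments, to half the square of a real standard Gaussian. This limit has variance $1/2$. Fatou's lemma gives $\liminf_{\lambda\to\infty}\lambda(\frac12-J(\lambda))\ge1/8$. Consequently
\[
\frac s2-\Lambda(s)\ge-\frac12+\int_0^\infty e^{-\lambda/s}\big(\tfrac12-J(\lambda)\big)\,d\lambda\longrightarrow\infty\qquad(s\to\infty).
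\]
This proves $\delta_\star>2$, and $\gamma_\star(\delta)=\infty$ for $\delta\le2$. By definition, $\gamma_\star(\delta)=0$ if and only if $\delta\ge\delta_\star$. \qed

\subsection{Proof of Theorem \ref{thm:up}}\label{sec:pfup}

\subsubsection{Roadmap of the proof}
By Lemma \ref{lem:thr}, either hypothesis implies that $\delta>2$ and that $\gamma+\delta\Lambda(s)>s$ for all $s>0$. We need two lemmas.

\begin{lemma}\label{lem:start}
Let $\delta>2$. With either start, Stage 2 satisfies $|\bx^\UH\bv^t|^2\to s_t$ and $\|\bPi\bv^t\|\to1$ in probability for each $t$. This also holds when the eigenvector is computed by $O(\log n)$ power iterations.
\end{lemma}

\begin{lemma}\label{lem:local}
Let $\delta>2$. There are $r_0,c\in(0,1)$ such that the following holds with high probability. For every $\hat\bx_k$ with $\dist(\hat\bx_k,\bx)\le r_0$, the step \eqref{eq:polyak} satisfies $\dist(\hat\bx_{k+1},\bx)\le(1-c)\,\dist(\hat\bx_k,\bx)$.
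\end{lemma}

Using \eqref{eq:trunc}, choose each $R_t$ so that $\Lambda_{R_t}(s_t)>0$ and $s_{t+1}-s_t\ge\frac12(\gamma+\delta\Lambda(s_t)-s_t)$. Since $\Lambda$ is continuous, $s_t\to\infty$. Fix $T$ with $2-2\sqrt{s_T/(1+s_T)}<r_0^2$. By Lemma \ref{lem:start}, $\dist(\hat\bx_0,\bx)\le r_0$ with high probability. Lemma \ref{lem:local} is uniform in the starting point, so it applies although $\hat\bx_0$ depends on $\bA$. The theorem follows.

\subsubsection{Proof of Lemma \ref{lem:start}}
Up to constants, the derivative in $p$ of the first term of \eqref{eq:M} is a conditional covariance of $Z$. It is therefore bounded for $y\le R_t$, and $g_t$ is admissible. We have $\E|U_t|^2=1$ and $\E[(\bar Z-\mu_t\bar B)U_t]=\sqrt{\Lambda_{R_t}(s_t)}$. Hence \eqref{eq:se} gives $\mu_{t+1}=\sqrt{s_{t+1}}$. Stage 2 commutes with multiplication by a phase, so Lemma \ref{lem:se} settles the case $\gamma>0$.

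For the spectral start we follow the idea of \cite{MV}. Here $\ell=2$ and $\tau=\delta e^{-2}$, so $\tau\ell^2>1$ and $s_0>0$. Consider an artificial run $(\tilde\bv^t,\tilde\bp^t)$ of \eqref{eq:amp}. It starts from $\tilde\bv^0=\sqrt{s_0}\,\bx+\be$ and $\tilde\bp^0=\bA\tilde\bv^0$, where $\be\perp\bx$ is a fixed unit vector. It uses $\beta_t=1$ and $g_t(p,y)=\sqrt\delta\,p\,\one\{y^2>2\}/(\tau\ell)$. The identity $(1+\ell)s_0+1=\tau\ell^2$ shows that $\E|U_t|^2=1$, $\mu_t=\sqrt{s_0}$ and $\sqrt\delta\,b_t=1/\ell$ for all $t$. So
\begin{equation}\label{eq:lin}
\tilde\bv^{t+1}=\frac{1+o(1)}{n\tau\ell}\bA^\UH\bm D\tilde\bp^t-\frac{\tilde\bv^t}\ell,\qquad
\tilde\bp^{t+1}=\bA\tilde\bv^{t+1}-\frac{\bm D\tilde\bp^t}{\tau\ell}.
\end{equation}
By \eqref{eq:v}, $\|\tilde\bv^1-\tilde\bv^0\|^2\to2$. By \eqref{eq:p}, \eqref{eq:v} and the law of large numbers,
\[
\|\tilde\bv^{t+2}-\tilde\bv^{t+1}\|^2=\frac{\|\tilde\bu^{t+1}-\tilde\bu^t\|^2}m+o_P(1)=\frac{\|\tilde\bv^{t+1}-\tilde\bv^t\|^2}{\tau\ell^2}+o_P(1).
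\]
Put $\epsilon_K=(\tau\ell^2)^{-K/2}$. Both $\|\tilde\bv^{K+1}-\tilde\bv^K\|^2$ and $\|\tilde\bp^{K+1}-\tilde\bp^K\|^2/m$ tend to $2\epsilon_K^2$. Insert this into \eqref{eq:lin}. With high probability, and with constants independent of $K$,
\[
\tilde\bp^K=\Big(\bm I+\frac{\bm D}{\tau\ell}\Big)^{-1}\bA\tilde\bv^K+O(\epsilon_K\sqrt n),\qquad
\frac1n\bA^\UH\bm D\bA\,\tilde\bv^K=\lambda\tilde\bv^K+O(\epsilon_K),
\]
where $\lambda=(1+1/\ell)(1+\tau\ell)$.

The second eigenvalue of $\bA^\UH\bm D\bA/n$ is at most $\|\bm D\bA\bPi\|^2/n$. Since $\bm D$ is independent of $\bA\bPi$, this is at most $(1+\sqrt\tau)^2+o_P(1)$. Moreover $\lambda-(1+\sqrt\tau)^2=(\sqrt{\tau\ell}-1/\sqrt\ell)^2>0$. So the component of $\tilde\bv^K$ orthogonal to the top eigenvector is $O(\epsilon_K)$. As $\|\tilde\bv^K\|^2\to1+s_0$, the pair $(\tilde\bv^K,\tilde\bp^K/\sqrt n)$ lies within $O(\epsilon_K)$ of a phase multiple of $(\bv^0,\bp^0/\sqrt n)$.

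Continue the artificial run after time $K$ with $t$ steps of Stage 2. Lemma \ref{lem:se} applies to the whole run. With high probability these $t$ steps form a Lipschitz map of $(\bv,\bp/\sqrt n)$, with a constant independent of $K$ and $n$. Letting $n\to\infty$ and then $K\to\infty$ proves the claim.

The argument also shows that the top eigenvalue tends to $\lambda$, so there is a constant spectral gap. Hence $O(\log n)$ power iterations find $\bv^0$ up to a phase and an error $o_P(1)$, which suffices. \qed

\subsubsection{Proof of Lemma \ref{lem:local}}
With high probability $\|\bA\|\le2\sqrt m$. We first show that there is $\kappa\in(0,1)$ such that, with high probability,
\begin{equation}\label{eq:sharp}
\frac1m\sum_j\big|\mathrm{Re}\big(\bar z_j(\bA\bh)_j\big)\big|\ge\kappa\|\bh\|\qquad\text{whenever }\bx^\UH\bh\in\mathbb R .
\end{equation}
Put $X_j(\bh)=\mathrm{Re}(\bar z_j(\bA\bh)_j)/y_j$. For a fixed unit $\bh$ these variables are i.i.d. Each is the sum of $(\bx^\UH\bh)y_j$ and an independent $\mathcal N(0,\|\bPi\bh\|^2/2)$ variable. One of the two summands has density bounded by an absolute constant, so the same is true of $X_j(\bh)$.

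Fix $\epsilon>0$ with $(1-3\epsilon)\delta>2$, and let $b>0$ be small. Take a net of mesh $b\sqrt\epsilon/2$ in the unit sphere of $\{\bh:\bx^\UH\bh\in\mathbb R\}$. The probability that some point of the net has fewer than $3\epsilon m$ indices with $|X_j|>2b$ is at most
\[
\big(6/(b\sqrt\epsilon)\big)^{2n}\,2^m\,(Cb)^{(1-3\epsilon)m}.
\]
This tends to zero if $b$ is small enough. Moving from a point of the net to a unit vector within the mesh changes at most $\epsilon m$ of the $X_j$ by more than $b$. For small $b$, with high probability at most $\epsilon m$ indices have $y_j<b$. So for every unit $\bh$ at least $\epsilon m$ terms in \eqref{eq:sharp} exceed $b^2$. This proves \eqref{eq:sharp} with $\kappa=\epsilon b^2$.

The rest is the argument of \cite{DDP}. Set $r_0=\kappa/16$. After a rotation by a phase, $\hat\bx_k=\bx+\bh$ with $\bx^\UH\bh$ real and $\|\bh\|=\dist(\hat\bx_k,\bx)\le r_0$. We may assume $\bh\ne\bm0$. Let $F=\|\bm r_k\|_1/m$. By \eqref{eq:sharp}, $F\ge2\kappa\|\bh\|-4\|\bh\|^2\ge\kappa\|\bh\|$. Entrywise we have $2\,\mathrm{Re}(\overline{\bA\hat\bx_k}\cdot\bA\bh)=\bm r_k+|\bA\bh|^2$. Hence $\mathrm{Re}(\bm d_k^\UH\bh)\ge F-4\|\bh\|^2\ge3F/4$. Also $\|\bm d_k\|\le16$. Therefore
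\[
\|\hat\bx_{k+1}-\bx\|^2\le\|\bh\|^2-\frac{F^2}{2\|\bm d_k\|^2}\le\Big(1-\frac{\kappa^2}{512}\Big)\|\bh\|^2 ,
\]
which proves the lemma. \qed

\subsection{Proof of Theorem \ref{thm:low}}\label{sec:pflow}

\subsubsection{Roadmap of the proof}
We bound the signal-to-noise ratio $\nn{\bx^\UH\bff}^2/\nn{\bPi\bff}^2$ by induction on the degree. The gradient of a polynomial with respect to one sensing vector is an estimator of lower degree. By induction, it cannot point too closely along $\bx$. Applied to derivatives of all orders, this shows that a polynomial gains no more from one measurement than is possible in the scalar channel $P=\sqrt\sigma Z+B$. Summing over the measurements gives the ratio $\gamma+\delta\Lambda(\sigma)$, which is below $\sigma$. To turn higher derivatives into estimators, we supply a bounded number of extra linear measurements for each degree. Their total number has to be a small fraction of $n$, and this allows degree $cn$.

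\emph{Constants.} Fix $\gamma+\delta\Lambda(\sigma)<\sigma_0<\sigma_1<\sigma$. Choose $\epsilon\in(0,1)$ with
\begin{equation}\label{eq:eps}
\sqrt{\gamma+(1+\epsilon)(\delta\Lambda(\sigma)+\epsilon)}+(3+2\sqrt\sigma)\sqrt\epsilon\le\sqrt{(1-\epsilon)\sigma_0}.
\end{equation}
By \eqref{eq:trunc}, there is $R\ge1$ with $\delta\Lambda_R(\sigma)<\delta\Lambda(\sigma)+\epsilon$ and $\delta\,\E[|Z|^2\one\{|Z|>R\}]<\epsilon$. Let $\Theta$ be an integer that is sufficiently large in terms of these constants, and put $L=5\Theta$. Finally choose $c_1\in(0,\epsilon]$ with $2c_1(R+\sqrt\sigma)^2\le\epsilon$.

\emph{Conditioning.} Let $\ba_1,\dots,\ba_m$ be the columns of $\bA^\UH$, and let $\ba_0=\sqrt n\,\bx^0$. Then
\begin{equation}\label{eq:config}
\ba_j=\zeta_j\bx+\bw_j,
\end{equation}
with $\zeta_0=\sqrt{\gamma n}$ and $\zeta_j=\bar z_j$ for $j\ge1$. Given $\bx$, the $\bw_j$ are i.i.d.\ $\CN(\bm0,\bPi)$ and independent of $(\bz,\by)$.

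Let $\mathcal G$ be the $\sigma$-field generated by $\by$ and the variables $z_j\one\{|z_j|>R\}$. Put $\mathcal J=\{1\le j\le m:|z_j|\le R\}$. Given $\mathcal G$, the signal is still uniform, and the $\zeta_j$ are independent of it and of each other. For $j\notin\mathcal J$, $\zeta_j$ is a constant. For $j\in\mathcal J$ define, under this conditional law and with $B\sim\CN(0,1)$ independent,
\[
\lambda_j=\E\big|\E[\zeta_j-\sqrt\sigma B\mid\sqrt\sigma\zeta_j+B]\big|^2 .
\]
The variables $\lambda_j\one\{j\in\mathcal J\}$ are i.i.d.\ with mean $\Lambda_R(\sigma)$. By the law of large numbers, the event
\[
\mathcal E_n=\Big\{\sum_{j\in\mathcal J}\lambda_j\le(\delta\Lambda(\sigma)+\epsilon)n,\quad \sum_{j=1}^m|z_j|^2\one\{|z_j|>R\}\le\epsilon n\Big\}\in\mathcal G
\]
has probability tending to one. In the model \eqref{eq:model} it depends only on $\by$. From now on we condition on $\mathcal G$, at an outcome in $\mathcal E_n$. The coefficients of an estimator are then constants.

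\emph{Auxiliary vectors.} We allow $k$ further vectors of the form \eqref{eq:config}, with fresh independent $\bw_j$ and $\zeta_j$. Each of these $\zeta_j$ may have any law on the unit circle. An auxiliary vector with $\zeta_j=1$ is called a \emph{probe}. We give weight $2$ to $\ba_1,\dots,\ba_m$, and weight $1$ to $\ba_0$ and to the auxiliary vectors.

\begin{proposition}\label{prop:main}
If $k+Ld\le c_1n$, then every equivariant polynomial $\bff$ of weight at most $d$ in $\ba_0,\dots,\ba_m$ and $k$ auxiliary vectors satisfies
\[
\nn{\bx^\UH\bff}^2\le\sigma_0\nn{\bPi\bff}^2 .
\]
\end{proposition}

By equivariance, conditioning on $\bx$ changes neither side. So we fix $\bx$ while proving the proposition. Write $\E_j$ for integration over $(\zeta_j,\bw_j)$, $N_j$ for the number operator of $\bw_j$, and $\bar\partial_j=\bx^\UH\bar\nabla_{\ba_j}=\partial/\partial\bar\zeta_j$. The next lemma is the core of the induction.

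\begin{lemma}[one measurement]\label{lem:one}
Let $k+Ld\le c_1n$, and assume Proposition \ref{prop:main} for all weights smaller than $d$. Let $h$ be an invariant polynomial of weight at most $d$ in $\ba_0,\dots,\ba_m$ and $k$ auxiliary vectors. Let $j\in\mathcal J$ and $\xi=(\zeta_j-\bar\partial_j)h$. Then
\begin{enumerate}
\item[(i)] $\nn{\E_j\xi}^2\le(1+\epsilon)\lambda_j\nn h^2$;
\item[(ii)] $\nn{(1+N_j)^{-1/2}\xi}\le(R+\sqrt\sigma)\nn h$.
\end{enumerate}
\end{lemma}

We prove the lemma, then the proposition, and finally remove the assumption of equivariance.

\subsubsection{Proof of Lemma \ref{lem:one}}
Fix a number $\zeta$ with $|\zeta|\le R$. Let $h(\zeta)$ denote $h$ evaluated at $\ba_j=\zeta\bx+\bw_j$, and let $h_{[l]}(\zeta)$ be its Hermite components in $\bw_j$. These are polynomials in $\zeta$, and $\partial,\bar\partial$ will act on $\zeta$. In Steps 1--3, the norms average over all variables except $\zeta$.

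\medskip\noindent\emph{Step 1: comparing derivatives along and across the signal.}
Put $\rho_0=|\zeta|^2/\Theta$; we may assume $\rho_0\le1/2$. Let $r\ge1$ and $N\le\Theta r$. Let $\nu$ be a probability measure on the sphere of radius $\sqrt{1-\rho_0}$ in $\mathbb R^N$. For independent $\bc,\bc'\sim\nu$ put
\[
\rho=\rho_0+\bc\cdot\bc',\qquad \omega_l=\E\rho^l .
\]
Powers of a positive semidefinite kernel are positive semidefinite, so $\omega_l\ge0$. We claim that
\begin{equation}\label{eq:key}
\sum_{a+b=r}\frac1{a!\,b!}\sum_{l\ge0}\omega_l\nn{\partial^a\bar\partial^bh_{[l]}(\zeta)}^2
\le\sigma_1^r\sum_{l\ge r}\binom lr\omega_{l-r}\nn{h_{[l]}(\zeta)}^2 .
\end{equation}
The left side vanishes if $r>d$, so assume $r\le d$.

The average of $\Theta$ probes has law $\CN(\bx,\bPi/\Theta)$. The difference of two probes, divided by $\sqrt2$, has law $\CN(\bm0,\bPi)$. From disjoint sets of new probes, form vectors $\bu_0,\dots,\bu_r$ of the first kind and $\bv_1,\dots,\bv_r,\bv'_1,\dots,\bv'_N$ of the second kind. This takes $(r+1)\Theta+2r+2N\le Lr$ probes. Set
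\[
\ba(\bc)=\zeta\bu_0+\sum_{i=1}^Nc_i\bv_i'=\zeta\bx+\bw(\bc).
\]
Each $\bw(\bc)$ has law $\CN(\bm0,\bPi)$, and $\bw(\bc),\bw(\bc')$ have correlation $\rho$ in the sense of \eqref{eq:mehler}.

Fix $a+b=r$. Evaluate the tensor $\nabla_{\ba_j}^a\bar\nabla_{\ba_j}^bh$ at $\ba_j=\ba(\bc)$, and average it over $\bc\sim\nu$. Contract its first $a$ indices with vectors $\bb_1,\dots,\bb_a$, and the others with $\bar\bb_{a+1},\dots,\bar\bb_r$. Call the result $G(\bb_1,\dots,\bb_r)$. It is an invariant polynomial in the $\bb_i$ and the remaining vectors.

Suppose that each $\bb_i$ is $\bu_i$ or $\bv_i$. A monomial of $h$ of degree $l$ in $\ba_j$ contributes to $G$ only if $l\ge r$. In that case $l$ factors of weight $2$ are replaced by $l$ factors of weight $1$. So $G$ has weight at most $d-r$.

As a function of one argument $\bb_i$, $G$ equals $\bb_i^\UH\bm V$ or its conjugate. Here $\bm V$ is an equivariant polynomial of weight at most $d-r$, independent of $(\bu_i,\bv_i)$. Since $(k+Lr)+L(d-r)\le c_1n$, the induction hypothesis applies to $\bm V$. For $\Theta\ge1/(\sigma_1-\sigma_0)$ it gives
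\[
\nn{\bu_i^\UH\bm V}^2=\nn{\bx^\UH\bm V}^2+\Theta^{-1}\nn{\bPi\bm V}^2\le\sigma_1\nn{\bPi\bm V}^2=\sigma_1\nn{\bv_i^\UH\bm V}^2 .
\]
Thus replacing $\bu_i$ by $\bv_i$ costs a factor of at most $\sigma_1$. Apply Jensen's inequality in $\bu_1,\dots,\bu_r$, and then make these replacements one at a time:
\begin{equation}\label{eq:hybrid}
\nn{G(\bx,\dots,\bx)}^2\le\nn{G(\bu_1,\dots,\bu_r)}^2\le\sigma_1^r\nn{G(\bv_1,\dots,\bv_r)}^2 .
\end{equation}
By \eqref{eq:mehler},
\[
\nn{G(\bx,\dots,\bx)}^2=\sum_{l\ge0}\omega_l\nn{\partial^a\bar\partial^bh_{[l]}(\zeta)}^2,\qquad
\nn{G(\bv_1,\dots,\bv_r)}^2=\sum_{l\ge r}\omega_{l-r}\nn{\nabla_{\bw_j}^a\bar\nabla_{\bw_j}^bh_{[l]}(\zeta)}^2 .
\]
Divide \eqref{eq:hybrid} by $a!\,b!$, sum over $a+b=r$, and use \eqref{eq:deriv}. This proves \eqref{eq:key}.

\medskip\noindent\emph{Step 2: proof of (ii).}
Take $r=1$, $N=4$ and $\bc=(\sqrt{1/2-\rho_0},\,\bm\theta/\sqrt2)$, with $\bm\theta$ uniform on the unit sphere of $\mathbb R^3$. The inner product of two independent copies of $\bm\theta$ is uniform on $[-1,1]$. So $\rho$ is uniform on $[0,1]$ and $\omega_l=1/(l+1)$. Then \eqref{eq:key} gives
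\[
\sum_l\frac{\nn{\bar\partial h_{[l]}(\zeta)}^2}{l+1}\le\sigma_1\nn{h(\zeta)}^2 .
\]
Integrating over $\zeta=\zeta_j$ yields $\nn{(1+N_j)^{-1/2}\bar\partial_jh}\le\sqrt\sigma\,\nn h$. Since $|\zeta_j|\le R$, (ii) follows.

\medskip\noindent\emph{Step 3: derivatives of all orders.}
Let $\phi=h_{[0]}$. We show that
\begin{equation}\label{eq:all}
\sum_{a,b\ge0}\frac{\nn{\partial^a\bar\partial^b\phi(\zeta)}^2}{\sigma^{a+b}\,a!\,b!}\le(1+\epsilon)\nn{h(\zeta)}^2 .
\end{equation}
For each $r\ge1$ use \eqref{eq:key} with $N=\Theta r$ and $\nu$ uniform, and keep only $l=0$ on the left. Since $\sum_{l\ge r}\binom lr|\rho|^{l-r}=(1-|\rho|)^{-r-1}$, we obtain
\[
\sum_{a+b=r}\frac{\nn{\partial^a\bar\partial^b\phi(\zeta)}^2}{a!\,b!}\le\sigma_1^r\Big(\nn{h_{[r]}(\zeta)}^2+e_r\nn{h(\zeta)}^2\Big),\qquad e_r=\E(1-|\rho|)^{-r-1}-1 .
\]
So \eqref{eq:all} holds provided that $\sum_{r\ge1}(\sigma_1/\sigma)^re_r\le\epsilon$.

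Choose $\eta>0$ with $\sum_{r\ge1}(\sigma_1/\sigma)^r((1+\eta)^{5r}-1)\le\epsilon$. There is a positive integer $K$ such that
\[
(1-|t|)^{-1}\le(1+\eta)(1-t^2)^{-K}\qquad\text{for all }|t|<1 .
\]
Indeed, the factor $1+\eta$ suffices near $t=0$, and elsewhere one uses $(1-|t|)^{-1}\le2(1-t^2)^{-1}$. Now $\rho=\rho_0+(1-\rho_0)t$, where $t$ is distributed as a coordinate of a uniform unit vector in $\mathbb R^N$. Hence $1-|\rho|\ge(1-R^2/\Theta)(1-|t|)$. The variable $1-t^2$ has the Beta$(\frac{N-1}2,\frac12)$ law, so for $\Theta>4K+1$,
\[
\E(1-t^2)^{-2Kr}=\prod_{i=1}^{2Kr}\Big(1+\frac1{\Theta r-1-2i}\Big)\le\exp\Big(\frac{2K}{\Theta-1-4K}\Big).
\]
Take $\Theta$ so large that this bound and $(1-R^2/\Theta)^{-1}$ are both at most $1+\eta$. Using $r+1\le2r$, we get $1+e_r\le(1+\eta)^{4r+1}\le(1+\eta)^{5r}$ for every $r\ge1$. This proves \eqref{eq:all}, with $\Theta$ independent of $r$, $d$ and $n$.

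\medskip\noindent\emph{Step 4: proof of (i).}
Fix all vectors other than $\ba_j$. Gaussian smoothing is a bijection on polynomials. So there is a polynomial $\psi$ with $\phi(\zeta)=\E_B\psi(\sqrt\sigma\zeta+B)$ for all $\zeta$. By \eqref{eq:scalar},
\[
\bar\partial\phi(\zeta)=\sqrt\sigma\,\E_B\big[B\psi(\sqrt\sigma\zeta+B)\big],\qquad
\E_B|\psi(\sqrt\sigma\zeta+B)|^2=\sum_{a,b}\frac{|\partial^a\bar\partial^b\phi(\zeta)|^2}{\sigma^{a+b}\,a!\,b!}.
\]
It follows that
\[
\E_j\xi=\E_{\zeta_j}\big[\zeta_j\phi(\zeta_j)-\bar\partial\phi(\zeta_j)\big]=\E_{\zeta_j,B}\big[(\zeta_j-\sqrt\sigma B)\,\psi(\sqrt\sigma\zeta_j+B)\big].
\]
Condition on $\sqrt\sigma\zeta_j+B$ and apply Cauchy--Schwarz. This gives $|\E_j\xi|^2\le\lambda_j\,\E_{\zeta_j,B}|\psi(\sqrt\sigma\zeta_j+B)|^2$. Average over the other vectors, and use \eqref{eq:all} for each value of $\zeta_j$. The result is (i). \qed

\subsubsection{Proof of Proposition \ref{prop:main}}
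We induct on $d$, for all admissible $k$ at once. For $d=0$ we have $\bff=\bm0$. Let $d\ge1$, so that $k+d+1\le k+Ld\le\epsilon n$. Decompose $\bff$ by Lemma \ref{lem:decomp}, and put $H^2=\sum_j\nn{h_j}^2$. Then
\[
\bPi\bff=\sum_j(\bw_j-\bar\nabla_{\bw_j})h_j,\qquad
\chi:=\bx^\UH\bff=\sum_j\xi_j,\qquad \xi_j=(\zeta_j-\bar\partial_j)h_j .
\]
The degree of a polynomial is at most its weight. So Lemma \ref{lem:fock} gives
\begin{equation}\label{eq:noise}
\nn{\bPi\bff}^2\ge(1-\epsilon)nH^2 .
\end{equation}

Let $\mathcal K$ be the set of indices outside $\mathcal J\cup\{0\}$, including the auxiliary ones. Since $R\ge1$, on $\mathcal E_n$ we have $|\mathcal K|\le\sum_{j\in\mathcal K}|\zeta_j|^2\le\epsilon n+k$. Put $\bm V=\sum_{j\notin\mathcal J}\bar\nabla_{\ba_j}h_j$. Each $\E_j$ is an orthogonal projection, so
\[
\nn\chi^2=\Big\langle\chi,\;\zeta_0h_0+\sum_{j\in\mathcal J}\E_j\xi_j\Big\rangle
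+\sum_{j\in\mathcal J}\langle\chi-\E_j\chi,\xi_j\rangle
+\Big\langle\chi,\sum_{j\in\mathcal K}\zeta_jh_j\Big\rangle
-\langle\chi,\bx^\UH\bm V\rangle .
\]
We bound the moduli of the four terms in turn.
\begin{enumerate}
\item By Lemma \ref{lem:one}(i), Cauchy--Schwarz and the definition of $\mathcal E_n$, the first is at most
\[
\sqrt{\gamma+(1+\epsilon)(\delta\Lambda(\sigma)+\epsilon)}\;\sqrt n\,H\nn\chi .
\]
\item The function $\chi$ is a sum of terms that each involve at most $d$ of the independent vectors $\ba_j$. Its Hoeffding decomposition therefore gives $\sum_j\nn{\chi-\E_j\chi}^2\le d\nn\chi^2$. Its Hermite degree is at most $d$, so $\sum_j\langle\chi,N_j\chi\rangle\le d\nn\chi^2$. Since $N_j\E_j=0$,
\[
\sum_j\nn{(1+N_j)^{1/2}(\chi-\E_j\chi)}^2\le2d\nn\chi^2 .
\]
By Lemma \ref{lem:one}(ii), the second term is at most $\sqrt{2d}\,(R+\sqrt\sigma)H\nn\chi\le\sqrt{\epsilon n}\,H\nn\chi$.
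\item By Cauchy--Schwarz, the third term is at most $\sqrt{2\epsilon n}\,H\nn\chi$.
\item The polynomial $\bm V$ is equivariant and has weight below $d$. The induction hypothesis and Lemma \ref{lem:fock} give $\nn{\bx^\UH\bm V}^2\le\sigma_0\nn{\bPi\bm V}^2\le\sigma(|\mathcal K|+1+d)H^2$. So the last term is at most $\sqrt{2\sigma\epsilon n}\,H\nn\chi$.
\end{enumerate}
Adding these bounds and using \eqref{eq:eps}, we find $\nn\chi^2\le(1-\epsilon)\sigma_0nH^2$. By \eqref{eq:noise}, this is at most $\sigma_0\nn{\bPi\bff}^2$. \qed

\subsubsection{From equivariant polynomials to all estimators}
Let $\bx$ be uniform again. Put $c=c_1/(5L)$ and $D=\lfloor cn\rfloor$. For large $n$ we have $(D+1)+L(3D+1)\le c_1n$.

\emph{Vector estimators.} Let $\mathcal P$ be the space of $\CC^n$-valued polynomials of degree at most $D$ in $\ba_0,\dots,\ba_m$. The unitary group acts on it by $(\bm U\cdot\bff)(\ba)=\bm U\bff(\bm U^{-1}\ba)$. This action preserves the Hermitian form
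\[
\mathcal Q(\bff)=\nn{\bx^\UH\bff}^2-\sigma_0\nn{\bPi\bff}^2 .
\]
Suppose that $\mathcal Q$ takes a positive value. Diagonalize it with respect to an invariant inner product. An eigenspace with positive eigenvalue contains an irreducible subrepresentation $\mathcal P_0$, on which $\mathcal Q$ is positive definite.

The space $\mathcal P$ is a quotient of a direct sum of representations $(\CC^n)^{\otimes a}\otimes(\overline{\CC^n})^{\otimes b}$ with $a+b\le D+1$. By complete reducibility, one of them admits a nonzero equivariant linear map $\mathcal T$ to $\mathcal P_0$. Define
\[
\tilde\bff(\ba,\bb_1,\dots,\bb_{a+b})=\mathcal T\big(\bb_1\otimes\dots\otimes\bb_a\otimes\bar\bb_{a+1}\otimes\dots\otimes\bar\bb_{a+b}\big)(\ba).
\]
This polynomial is equivariant. Let the $\bb_i$ be auxiliary vectors. Then $\tilde\bff$ has weight at most $3D+1$, and Proposition \ref{prop:main} gives $\nn{\bx^\UH\tilde\bff}^2-\sigma_0\nn{\bPi\tilde\bff}^2\le0$.

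The polynomial $\tilde\bff$ is linear or conjugate-linear in each $\bb_i$. So this difference depends on the law of $\bb_i$ only through $\E[\bb_i\bb_i^\UH\mid\bx]=\bm I$. We may therefore replace the $\bb_i$ by standard Gaussian vectors independent of everything else. The difference then equals $\E_{\bb}\mathcal Q(\tilde\bff(\cdot,\bb))$. This is positive, because $\tilde\bff(\cdot,\bb)$ lies in $\mathcal P_0$ and is nonzero with positive probability. We have reached a contradiction.

Hence $\mathcal Q\le0$, and so $\nn{\bx^\UH\bff}^2\le q\nn\bff^2$ for all $\bff\in\mathcal P$. In particular $\nn{\bff-\bx}^2\ge1-2\sqrt q\,\nn\bff+\nn\bff^2\ge1-q$.

\emph{Matrix estimators.} The risk $\nn{\bm F-\bx\bx^\UH}^2$ is convex in $\bm F$ and invariant under the unitary group. By averaging, we may assume $\bm F(\bm U\ba)=\bm U\bm F(\ba)\bm U^\UH$. Then $G(\bb_1,\bb_2)=\bb_1^\UH\bm F\bb_2$ is invariant. Let $t_{11},t_{10},t_{01},t_{00}$ be the values of $\nn\cdot^2$ at $\bx^\UH\bm F\bx$, $\bx^\UH\bm F\bPi$, $\bPi\bm F\bx$ and $\bPi\bm F\bPi$.

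Form $\bu_1,\bu_2,\bv_1,\bv_2$ from $2\Theta+4\le L$ probes. Argue as for \eqref{eq:hybrid}, using Proposition \ref{prop:main} with weight $2D+1$, and replace one or both arguments. This gives
\[
t_{11}\le\sigma_1(t_{10}+t_{00}/\Theta),\qquad t_{11}\le\sigma_1(t_{01}+t_{00}/\Theta),\qquad t_{11}\le\sigma_1^2t_{00}.
\]
The four numbers sum to $\nn{\bm F}^2$, so $(1+1/\sigma_1)^2t_{11}\le(1+2/\Theta)\nn{\bm F}^2$. Since $\sigma_1<\sigma$ and $\Theta$ is large, $t_{11}\le q^2\nn{\bm F}^2$. As before, it follows that $\nn{\bm F-\bx\bx^\UH}^2\ge1-q^2$.

All of these bounds hold conditionally on $\mathcal G$, on the event $\mathcal E_n$. Integrating over $\mathcal E_n$ gives \eqref{eq:ratio} and \eqref{eq:mse}. \qed

\appendix
\section{Proof of Theorem \ref{thm:real}}\label{app:real}
We go through the places where the field enters Section \ref{sec:proofs}.

\subsection{The thresholds}
Formula \eqref{eq:J} holds with $\xi\sim\mathcal N(0,1)$ and $X$ the square of a standard Gaussian. The same projection gives $J(\lambda)\ge2\lambda/(1+2\lambda)$. Also $J(\lambda)<1$, because $\xi$ is not a function of $|\sqrt\lambda+\xi|$. Hence $\Lambda(s)/s\to1$ as $s\to\infty$, and $\liminf_{s\to0}\Lambda(s)/s\ge2$. So $\delta_\star<\infty$, and $\gamma_\star(\delta)<\infty$ for $\delta>1$.

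For $s\ge1$, the density of $\sqrt{sX}$ on $[0,1]$ is at least a constant times $s^{-1/2}$. Therefore, for some $c'>0$,
\[
s-\Lambda(s)=-1+(1+s)\,\E[1-J(sX)]\ge-1+c'\sqrt s .
\]
This gives $\delta_\star>1$, and $\gamma_\star(\delta)=\infty$ for $\delta\le1$.

\subsection{Exact recovery}
The hypotheses of Theorem \ref{thm:up} now imply $\delta>1$. The proof of Lemma \ref{lem:se} is unchanged. The proof of Lemma \ref{lem:start} needs only $\tau\ell^2>1$. Here $\PP(Y^2>2)=\mathrm{erfc}(1)<0.16$ and $\E[(Y^2-1)\one\{Y^2>2\}]=2/(e\sqrt\pi)>0.4$. Hence $\tau\ell^2>\delta>1$.

In Lemma \ref{lem:local}, the Gaussian summand of $X_j$ has variance $\|\bPi\bh\|^2$. The exponent $2n$ in the size of the net becomes $n$, so it is enough that $(1-3\epsilon)\delta>1$. The bound $\|\bA\|\le2\sqrt m$ still holds with high probability.

\subsection{The lower bound}
Use the orthogonal group, whose invariant polynomials are generated by the inner products \cite{Weyl}. The mixed tensor spaces become $(\mathbb R^n)^{\otimes a}$, and auxiliary vectors have $\zeta_j\in\{-1,1\}$. Both Wirtinger derivatives become the ordinary derivative, whose adjoint is $w-\partial/\partial w$. Each sum over $a+b=r$ with coefficients $1/(a!\,b!)$ becomes the single derivative of order $r$ with coefficient $1/r!$.

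With these conventions, \eqref{eq:mehler}--\eqref{eq:scalar} are the usual identities for real Hermite polynomials. The proofs of Lemmas \ref{lem:fock} and \ref{lem:decomp} and all of Section \ref{sec:pflow} then apply line by line. \qed

\end{document}
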